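\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
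\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title[Translates of smooth semistable curves]{Equidistribution and Birkhoff Genericity for Expanding Translates of Smooth Semistable Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Homogeneous spaces, equidistribution, Birkhoff genericity, Ratner's theorem, Schubert varieties, Dirichlet's theorem}
\subjclass[2020]{37A17; 22E40; 14L24; 11J83}

\begin{document}

\begin{abstract}
We consider a smooth curve or submanifold in a semisimple group $G$, translated by a diagonalizable flow on a finite volume quotient $L/\Lambda$ of a Lie group $L\supset G$. We assume only that its jets avoid the unstable Schubert varieties almost everywhere. We show that the translates converge to an explicit average of homogeneous measures. If $\Lambda$ is arithmetic or $L$ has real rank one, almost every individual point is Birkhoff generic for a homogeneous measure. This extends P.~Yang's theorem from analytic to smooth curves, makes it pointwise, and answers questions of Solan and Wieser. As an application we find how often the weighted Dirichlet theorem can be improved at a typical point of a submanifold of matrices.

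The proof uses Kempf's instability theory, Ratner's theorems, linearization, and a count of the scales at which lattice vectors become bounded.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Margulis \cite{Mar02} asked for the limiting distribution of translates of a measure carried by a submanifold of a homogeneous space. Shah \cite{Sha09a,Sha10} studied the case of a curve pushed by a diagonal flow, and used it to show that Dirichlet's theorem cannot be improved on analytic curves in $\R^n$. P.~Yang \cite{Yan20} then treated analytic curves in an arbitrary semisimple group. He proved that if the curve lies in no \emph{unstable Schubert variety}, then its translates equidistribute unless they are trapped by an intermediate closed orbit.

Later work has gone in two directions. The first removes analyticity. This was done by Shah \cite{Sha09b} for $\SO(n,1)$, by Shah and Yang \cite{SY18,SY22} for curves in $\R^n\subset\SL_{n+1}(\R)$, and by Shin \cite{Shin25} for products of groups $\SO(n,1)$. These proofs rest on weight computations particular to the group.

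The second direction asks whether almost every point of the curve has an equidistributed orbit. Following \cite{CE15,FSU18,Shi20}, Solan and Wieser \cite{SW23} proved this on $\SL_d(\R)/\SL_d(\Z)$ for flows with two eigenvalues, and for analytic curves lying in no weakly constraining pencil and no partial flag subvariety. They asked for extensions to non-abelian horospheres, to smooth curves, and to actions on quotients of larger Lie groups.

In this article we treat both directions for all semisimple groups and all diagonalizable flows. We make no assumption about intermediate orbits; instead we identify the limit in every case. This settles the first two problems of Solan and Wieser, and the third for arithmetic lattices.

\subsection{Semistable maps}
Let $G$ be the identity component of the group of real points of a semisimple algebraic group over $\R$. Let $L\supset G$ be a connected Lie group, $\Lambda$ a lattice in $L$, and $x_0\in L/\Lambda$. Let $a_t=\exp(tA)$, where $A\in\fg$ is nonzero and $\ad A$ is diagonalizable over $\R$. Denote by $Z$ the centralizer of $A$ in $G$, by $U^+$ and $U^-$ the expanding and contracting horospherical subgroups of $G$, and put $P=U^-Z$.

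We call the eigenvalues of $A$ on a space $V$ its \emph{weights}, and write $V=V^-\oplus V^0\oplus V^+$ according to their sign. Put $V^{0-}=V^0\oplus V^-$, let $\pi^-,\pi^0,\pi^+$ be the projections, and put $\pi^{0+}=\pi^0+\pi^+$.

For each conjugacy class of maximal proper parabolic subgroups of $G$, fix a nontrivial irreducible representation in which a member of the class preserves a line. The nonzero vectors in the $G$-translates of these lines are called \emph{extremal}. For $\SL_d(\R)$ we take the decomposable vectors of $\ext^j\R^d$, $0<j<d$. For an extremal vector $p$ put
\[
\cS(p)=\{h\in G:\pi^{0+}(hp)=0\}.
\]
The set $\cS(p)$ is the preimage of a finite union of unstable Schubert varieties in the sense of \cite{Yan20}, and the preimage of each such variety lies in some $\cS(p)$; see Lemma~\ref{lem:kempf}.

\begin{definition}[Semistability]
Let $O\subset\R^\nu$ be a bounded open set. A $C^k$ map $\phi\colon O\to G$ is \emph{$k$-semistable at $s$} if, for every extremal vector $p$, the $k$-jet of $\pi^{0+}(\phi(\cdot)p)$ at $s$ is nonzero.
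\end{definition}

The extremal lines form a compact set, so this is an open condition on the jet of $\phi$. Our standing hypothesis is the following.
\begin{enumerate}[(a)]
\item $\phi$ is $k$-semistable at almost every point and is of class $C^r$, where $r$ exceeds a constant depending only on $G,L,A,k,\nu$.
\end{enumerate}
By openness, everything below also applies to $C^\infty$ maps for which $k$ depends on the point. For an analytic curve, the hypothesis says exactly that the curve lies in no unstable Schubert variety. This is condition (a) of \cite[Theorem 1.3]{Yan20}.

\subsection{Equidistribution of translated measures}
A \emph{homogeneous measure} is an invariant probability measure on a closed orbit of a closed subgroup of $L$. In Section~\ref{sec:models} we attach to each $h\in G$ an $a_t$-invariant homogeneous measure $\mu_h$. It is carried by a closed finite volume orbit that meets $U^-hx_0$, and depends measurably on $h$.

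\begin{theorem}[Equidistribution]\label{thm:A}
Suppose that $\phi$ satisfies (a). Then for all $f\in C_c(L/\Lambda)$ and $\xi\in L^1(O)$,
\begin{equation}\label{eq:A}
\lim_{t\to\infty}\int_O f(a_t\phi(s)x_0)\,\xi(s)\,ds=\int_O\mu_{\phi(s)}(f)\,\xi(s)\,ds.
\end{equation}
Moreover, there is $\kappa=\kappa(L,A)>0$ such that if $\nu=1$, then at all but countably many $k$-semistable points $s$,
\begin{equation}\label{eq:shrink}
\lim_{t\to\infty}\frac12\int_{-1}^1 f\big(a_t\phi(s+e^{-\kappa t}\eta)x_0\big)\,d\eta=\mu_{\phi(s)}(f).
\end{equation}
\end{theorem}

We call $\Lambda$ \emph{arithmetic} if there are a linear algebraic $\Q$-group $\mathbf L$ and a surjective homomorphism $L\to\mathbf L(\R)^\circ$ with finite kernel, mapping $\Lambda$ onto a subgroup of $\mathbf L(\Q)$ commensurable with $\mathbf L(\Z)$. The group $\mathbf L$ need not be semisimple.

\begin{theorem}[Birkhoff genericity]\label{thm:B}
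Suppose that $\Lambda$ is arithmetic, or that $L$ is semisimple with finite center and real rank one. If $\phi$ satisfies (a), then for almost every $s\in O$ and every $f\in C_c(L/\Lambda)$,
\begin{equation}\label{eq:B}
\lim_{T\to\infty}\frac1T\sum_{t=1}^Tf(a_t\phi(s)x_0)=\lim_{T\to\infty}\frac1T\int_0^Tf(a_t\phi(s)x_0)\,dt=\mu_{\phi(s)}(f).
\end{equation}
\end{theorem}

In the setting of \cite{Yan20} we obtain a sharp criterion.

\begin{corollary}\label{cor:C}
Suppose that $Gx_0$ is dense, that $A$ projects nontrivially to each simple factor of $\fg$, and that $\phi$ satisfies (a). Let $\mu_{L/\Lambda}$ be the $L$-invariant probability measure. The following are equivalent.
\begin{enumerate}
\item[(b)] For each $g\in G$ and each proper closed connected subgroup $F\supset\{a_t\}$ of $L$ such that $Fgx_0$ is closed and has finite volume, the set $\{s:\phi(s)\in P(F\cap G)g\}$ is null.
\item[(c)] $|O|^{-1}\int_Of(a_t\phi(s)x_0)\,ds\to\mu_{L/\Lambda}(f)$ for all $f\in C_c(L/\Lambda)$.
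\item[(d)] $\mu_{\phi(s)}=\mu_{L/\Lambda}$ for almost every $s$.
\end{enumerate}
For $\Lambda$ as in Theorem~\ref{thm:B}, they are also equivalent to $\phi(s)x_0$ being Birkhoff generic for $\mu_{L/\Lambda}$ for almost every $s$.
\end{corollary}

\begin{remark}
\begin{enumerate}[(1)]
\item Theorem~\ref{thm:B} yields \eqref{eq:B} for every irreducible lattice in a semisimple group $L$ with finite center and no compact factors. In higher rank, Margulis' theorem \cite{Mar91} gives a compact group $K$ and an arithmetic lattice in $L\times K$ projecting onto a finite index subgroup of $\Lambda$. The conclusion descends to $L/\Lambda$, and \eqref{eq:A} identifies the limit. Theorem~\ref{thm:A} holds for all lattices, but we do not prove \eqref{eq:B} for the remaining ones, such as products with a non-arithmetic factor.
\item Semistability cannot be dropped. Suppose that $L/\Lambda=\SL_d(\R)/\SL_d(\Z)$ and $\phi(O)\subset\cS(p)$. If the subspace defined by $p$ is rational for $x_0$, then every trajectory $a_t\phi(s)x_0$ diverges. For unstable curves the answer depends on Diophantine properties of $x_0$; see \cite{SY26}.
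\item We do not optimize $r$ or $\kappa$. For the groups they treat, \cite{Sha09b,SY18,SY22,Shin25} give better values.
\end{enumerate}
\end{remark}

\subsection{Dirichlet's theorem on matrices}
Fix positive numbers $w_1,\dots,w_m$ and $w'_1,\dots,w'_n$ with $\sum w_i=\sum w'_j=1$. For $\Psi\in M_{m\times n}(\R)$, $0<\lambda<1$ and $N\ge1$, consider the system
\begin{equation}\label{eq:dir}
|(\Psi\mathbf p+\mathbf q)_i|<\lambda N^{-w_i},\qquad |p_j|<\lambda N^{w'_j},\qquad(\mathbf q,\mathbf p)\in\Z^{m+n}\setminus\{0\}.
\end{equation}
Following Davenport and Schmidt \cite{DS70}, one asks whether it is soluble for all large $N$. Take $G=L=\SL_{m+n}(\R)$, $x_0=\Z^{m+n}$ and $A=\mathrm{diag}(w_1,\dots,w_m,-w'_1,\dots,-w'_n)$. Let $K_\lambda$ be the set of unimodular lattices with no nonzero vector of supremum norm less than $\lambda$.

\begin{theorem}[Frequency of improvability]\label{thm:D}
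Let $\Psi\colon O\to M_{m\times n}(\R)$, and suppose that $\phi=\left(\begin{smallmatrix}I&\Psi\\0&I\end{smallmatrix}\right)$ satisfies (a) and (b). Then for almost every $s$ and every $0<\lambda<1$, the set of $N$ for which \eqref{eq:dir} is insoluble for $\Psi(s)$ has logarithmic density $\mu_{L/\Lambda}(K_\lambda)>0$. Given any sequence $N_i\to\infty$, for almost every $s$ this set contains infinitely many $N_i$.

If $m=1$, both hypotheses hold whenever $\Psi$ is $C^r$ and the partial derivatives of $(1,\Psi)$ of order at most $k$ span $\R^{n+1}$ almost everywhere.
\end{theorem}

For equal weights and analytic curves, (a) means that the curve lies in no constraining pencil \cite[Theorem 6.6]{Yan20}. The density statement was obtained in \cite{SW23} for equal weights and analytic curves, under the stronger hypotheses recalled above.

\subsection{Organization of the paper}
In Section~\ref{sec:linear} we prove linear stability on exponentially shrinking intervals, for all groups at once. The idea of replacing the curve by its Taylor polynomial on such intervals comes from \cite{Sha09b,SY18,SY22}.

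In Section~\ref{sec:models} we define $\mu_h$ and reduce to a curve that meets no obstruction.

In Section~\ref{sec:sing} we apply Ratner's theorem and linearization, and prove Theorem~\ref{thm:A} for curves.

In Section~\ref{sec:birk} we prove Theorem~\ref{thm:B} for curves. As in \cite{SW23}, we combine martingales with quantitative non-divergence. There, vectors that stay bounded on long intervals are shown to be rare. For semistable curves they need not be. We show instead that they appear only at a few \emph{critical scales}, and that each scale is critical at few times.

In Section~\ref{sec:app} we pass to submanifolds and deduce the remaining statements.

\section{Linear stability on shrinking intervals}\label{sec:linear}
Representations are finite-dimensional, and carry Euclidean norms for which the weight spaces are orthogonal. When quoting facts about algebraic groups we pass to the simply connected algebraic cover of $G$, on which every representation is algebraic. Until Section~\ref{sec:app} we assume $\nu=1$.

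We begin with Yang's consequence of Kempf's theorem.

\begin{lemma}\label{lem:kempf}
Let $v\ne0$ be a vector in a representation $V$ of $G$, and let $\ell$ be the real rank of $G$. There are extremal vectors $p_1,\dots,p_\ell$ such that $\{h:hv\in V^-\}\subset\bigcup_i\cS(p_i)$.
\end{lemma}

\begin{proof}
Choose a maximal split torus containing $\{a_t\}$ and positive roots for which $A$ is dominant. Let $B$ be the minimal parabolic subgroup given by the negative roots. Only the signs of finitely many rational linear forms at $A$ matter, so we may assume that $A$ is a cocharacter. By \cite[Proposition 2.4]{Yan20} there are $g_0\in G$ and a dominant cocharacter $\delta$ such that
\[
\{h:hv\in V^-\}\subset\bigcup_{(\delta,wA)>0}Pw^{-1}Bg_0^{-1},
\]
where $w$ runs over the Weyl group. Let $p_1',\dots,p_\ell'$ be extremal eigenvectors of $B$, one of each type. Their characters are negative multiples of the fundamental weights $\omega_i$. Hence $\cS(p_i')$ is the union of the cells $Pw^{-1}B$ with $\omega_i(wA)>0$. Since $(\delta,\cdot)$ is a non-negative combination of the $\omega_i$, we may take $p_i=g_0p_i'$.
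\end{proof}

\begin{lemma}\label{lem:loj}
Given a representation $V$ and an integer $k$, the following holds for large $r$. If a $C^r$ curve $\phi$ is $k$-semistable at $s$, then $\pi^{0+}(\phi(\cdot)v)$ has nonzero $r$-jet at $s$ for every nonzero $v\in V$.
\end{lemma}

\begin{proof}
Put $Q_1(h)=\|\pi^{0+}hv\|^2$ and $Q_2(h)=\prod_i\|\pi^{0+}hp_i\|^2$, with $p_i$ as in Lemma~\ref{lem:kempf}. These are polynomials whose degrees are bounded independently of $v$, and $Q_2$ vanishes wherever $Q_1$ does on $G$. The \L ojasiewicz inequality gives $Q_2^{\,e}\le CQ_1$ on a compact semialgebraic neighborhood of $\phi(s)$ in $G$. The exponent $e$ can be bounded in terms of $G$ and the degrees \cite{Sol91}. Semistability gives $Q_2(\phi(s+\eta))\ge c|\eta|^{2k\ell}$ for small $\eta$. Thus any $r\ge ek\ell$ works.
\end{proof}

Let $\ext^*$ denote the full exterior algebra, and put $W_0=\ext^*(\ext^*\fl)$. Let $N_0=\dim W_0$, let $\beta_0$ be the least positive weight of $W_0$, and let $\beta_1$ be the largest absolute value of a weight. Put
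\[
\kappa=\beta_0/4N_0,\qquad B_T=[-e^{-\kappa T},e^{-\kappa T}].
\]
We take $r$ so large that $r>N_0$, that $\kappa r\ge3\beta_1$, and that Lemma~\ref{lem:loj} applies to $\ext^*W_0$.

We say that a curve $\phi$ of operators on a space $W$ satisfies $(*)$ at $s$ if, for $w\in W$,
\begin{equation}\tag{$*$}
\pi^0\phi(s)w=0\ \text{ and }\ \pi^+\phi^{(j)}(s)w=0\ \ (0\le j\le N_0)\quad\Longrightarrow\quad w=0.
\end{equation}
This property passes to invariant subspaces. It is unchanged if $\phi$ is multiplied on the left by a $C^r$ curve in $P$, or on the right by a constant.

\begin{proposition}\label{prop:star}
A $C^r$ curve $\phi$ in $G$ satisfies $(*)$ in $W_0$ at all but countably many of its $k$-semistable points.
\end{proposition}

\begin{proof}
Put $K_j(s)=\bigcap_{i\le j}\ker\pi^+\phi^{(i)}(s)$. For each $s$ there is $j\le N_0$ with $K_j(s)=K_{j+1}(s)$. Suppose that $(*)$ fails on an uncountable set $S$ of $k$-semistable points. Shrinking $S$, we may assume that $j$ and $b=\dim K_j(s)\ge1$ are constant on $S$. We may also assume that one fixed minor of maximal rank of the matrix $(\pi^+\phi^{(i)}(s))_{i\le j}$ is nonzero on $S$. Keeping only the condensation points, we may assume that $S$ has no isolated point.

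Cramer's rule gives a coordinate subspace $W'$ and $C^1$ functions $v_1,\dots,v_b$ near $S$ with two properties. They are constant modulo $W'$. For $s\in S$ they form a basis of $K_j(s)$, and $K_j(s)\cap W'=0$. Differentiating the identity $\pi^+\phi^{(i)}v_e=0$ along $S$, we get
\[
\pi^+\phi^{(i)}v_e'=-\pi^+\phi^{(i+1)}v_e=0\qquad(i\le j),
\]
because $K_j=K_{j+1}$ on $S$. So $v_e'(s)\in K_j(s)\cap W'=0$. Hence $w=v_1\wedge\dots\wedge v_b$ satisfies $w'=0$ on $S$.

For $s\in S$, the space $\phi(s)K_j(s)$ lies in $W_0^{0-}$. Since $(*)$ fails, it contains a nonzero vector of $W_0^-$. Therefore $\pi^{0+}\phi(s)w(s)=0$ on $S$. Differentiating repeatedly along $S$ and using $w'=0$, we obtain $\pi^{0+}\phi^{(i)}(s)w(s)=0$ for all $i\le r$. This contradicts Lemma~\ref{lem:loj} for the vector $w(s)$.
\end{proof}

\begin{lemma}[Linear stability]\label{lem:stab}
Suppose that the weights of $W$ are among those of $W_0$, and that $\phi$ satisfies $(*)$ in $W$ at $s$. There is $c>0$ such that for large $T$, all $t\ge T/4$ and all $w\in W$,
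\[
\sup_{\eta\in B_T}\|a_t\phi(s+\eta)w\|\ge c\|w\|.
\]
\end{lemma}

\begin{proof}
Let $\|w\|=1$. By $(*)$, one of the vectors $\pi^0\phi(s)w$, $\pi^+\phi^{(j)}(s)w$ $(j\le N_0)$ has norm at least some constant $c_1>0$. If it is the first, take $\eta=0$. Otherwise Taylor's formula gives $\sup_{B_T}\|\pi^+\phi(s+\eta)w\|\ge c_2e^{-\kappa N_0T}$ for large $T$. The element $a_t$ expands $W^+$ by at least $e^{\beta_0t}\ge e^{\kappa N_0T}$.
\end{proof}

\section{Algebraic obstructions and the limit measures}\label{sec:models}
Conjugating $\Lambda$, we assume that $x_0=e\Lambda$. Let $\cH(L,\Lambda)$ be the class of closed connected subgroups $H$ such that $H\cap\Lambda$ is a lattice in $H$, and the $\Ad$-unipotent one-parameter subgroups of $H$ generate a group acting ergodically on $H/H\cap\Lambda$. This class is countable \cite{Rat91a}. If $M$ is generated by $\Ad$-unipotent one-parameter subgroups, then $\overline{Mgx_0}=Fgx_0$ for a group $F\supset M$ with $g^{-1}Fg\in\cH(L,\Lambda)$ \cite{Rat91b,Sha91}.

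\subsection{The measures $\mu_h$}
\begin{definition}[Model]
A \emph{model} is a pair $(M,g)$, where $g\in G$ and $M$ is a connected subgroup of $G$ whose Lie algebra $\fm$ contains $A$ and is generated by $\fm^+$ and $\fm^-$. Its \emph{dimension} is $\dim F$, where $\overline{Mgx_0}=Fgx_0$. It \emph{covers} $h$ if $h\in PMg$. We write $M^+=\exp\fm^+$.
\end{definition}

Since $\fm^\pm=[A,\fm^\pm]$, the algebra $\fm$ is perfect, and hence algebraic. Every $h$ is covered by the model $(M,h)$ in which $M$ is generated by $U^+$ and $U^-$.

We shall use the following observation twice. Let $\fs\ni A$ be a subalgebra of $\fg$, and let $\fm'$ be generated by $\fs^\pm$. Then $\fm'$ is an ideal of $\fs$ and $\fs=\fs^0+\fm'$. So the corresponding connected subgroups satisfy $PS=PM'$.

\begin{lemma}\label{lem:count}
There is a countable family of models with the following property. Every $h\in G$ lies in $PM^+g$ for a member $(M,g)$ whose dimension is minimal among all models covering $h$.
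\end{lemma}

\begin{proof}
Fix $H\in\cH(L,\Lambda)$, and let $H_G$ be the connected subgroup with Lie algebra $\fh_G=\fh\cap\fg$. If $A'\in\Ad(G)A\cap\fh_G$, then $[\fg,A']\cap\fh_G=[\fh_G,A']$, because $\ad A'$ is semisimple. So the $H_G$-orbits in $\Ad(G)A\cap\fh_G$ are open. Hence $\{g:\Ad(g^{-1})A\in\fh_G\}$ is a countable union of double cosets $Zg'H_G$. For each representative $g'$, let $\fm'$ be generated by $\fs^\pm$, where $\fs=\Ad(g')\fh_G$.

Let $(M,g)$ be a model with $g^{-1}Fg=H$. Then $g\in zg'H_G$ for some $z\in Z$ and some representative $g'$. We have $\Ad(z^{-1})\fm\subset\fs$, and so $\Ad(z^{-1})\fm\subset\fm'$. Thus $(M',g')$ is a model, and $PMg\subset Pg'H_G=PM'g'$. Its dimension is at most $\dim H$, since $M'g'x_0\subset g'Hx_0$.

Finally, $M'$ is covered by countably many right translates $(M'\cap P)M'^+m$ with $m\in M'$. The models $(M',mg')$ form the required family.
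\end{proof}

Enumerate this family. Given $h$, take the first member $(M,g)$ with the stated property, and write $h=nzug$ with $n\in U^-$, $z\in Z$ and $u\in M^+$. We define $\mu_h$ to be the translate by $z$ of the $F$-invariant probability measure on $Fgx_0$. It is homogeneous and $a_t$-invariant, and its support contains $n^{-1}hx_0$.

The next lemma is a variant of the arguments of \cite[Section 5]{Yan20}.

\begin{lemma}\label{lem:struct}
Let $v$ be a vector in a representation $V$ of $G$. There are countably many extremal vectors $p_i$ such that each $h\notin\bigcup_i\cS(p_i)$ with $hv\in V^{0-}$ is covered by a model $(M,g)$ for which $M$ fixes $gv$.
\end{lemma}

\begin{proof}
Let $b=\dim Gv$. For $x\in V$, let $w(x)\in\operatorname{Hom}(\ext^b\fg,\ext^bV)$ be the $b$-th exterior power of the map $Y\mapsto Yx$. Then $w$ is equivariant and $w(v)\ne0$. Put $v_0=\lim_{t\to\infty}a_thv$. By Lemma~\ref{lem:kempf} applied to $w(v)$, we have $w(v_0)\neq0$ unless $h$ lies in one of finitely many sets $\cS(p)$. In that case $\dim Gv_0\ge b$. The orbit $Gv$ is semialgebraic, so its frontier has smaller dimension. Therefore $v_0\in Gv$.

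The stabilizer of $v_0$ in $\fg$ contains $A$, so it has an $\ad A$-invariant complement $\fr$. The map
\[
\fr^-\times\fr^0\times\fr^+\ni(Y^-,Y^0,Y^+)\longmapsto\exp(Y^-)\exp(Y^0)\exp(Y^+)v_0
\]
is $a_t$-equivariant, and is a chart of $Gv$ near $v_0$. A trajectory converging to $v_0$ eventually has $Y^+=0$ in this chart, so $hv\in Pv_0$. The chart also shows that the $Z$-orbits in $Gv\cap V^0$ are open, and so there are countably many. Consequently $h$ lies in one of countably many sets $PSg$, where $gv\in V^0$ and $S$ is the identity component of the stabilizer of $gv$.

Let $\fm$ be generated by $\fs^\pm$. If $A\in\fm$, then $(M,g)$ is the desired model. Suppose that $A\notin\fm$. Choose a maximal reductive subalgebra of $\fs$ containing $A$. The component of $A$ in its derived algebra lies in $\fm$, so the central component is nonzero. Hence the complexification of $S$ has a character $\chi$ with $d\chi(A)\ne0$.

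Every rational module of the stabilizer of a vector embeds in a rational module of the ambient group \cite{BHM63}. We apply this to the modules induced from $\chi$ and $\chi^{-1}$. We get a nonzero vector $w$ in a complex representation of $G$ that is an eigenvector of $S$ and has negative weight. Then $a_t$ contracts every vector in $PSw$. By Lemma~\ref{lem:kempf}, the set $PSg$ lies in finitely many sets $\cS(p)$.
\end{proof}

\subsection{Reduction to curves without obstructions}
A subset of a vector space is \emph{locally finite} if it meets each bounded set in a finite set.

\begin{definition}[System]
A \emph{system} consists of a connected Lie group $F$, a lattice $\Gamma$, an element $A\in\ff$ with $\ad A$ diagonalizable over $\R$, a $C^r$ curve $u$ in $\exp\ff^+$, and a subset $S$ of the domain of $u$. With $V=\ext^*\ff$, we require the following.
\begin{enumerate}[(S1)]
\item The group generated by $\exp\ff^\pm$ has dense image in $F/\Gamma$.
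\item The weights of $\ext^*V$ are among those of $W_0$, and $u$ satisfies $(*)$ in $\ext^*V$ at every point of $S$.
\item If $v\in V$ is not fixed by $F$ and $\Gamma v$ is locally finite, then $u(s)v\in V^{0-}$ for only countably many $s\in S$.
\end{enumerate}
The system is \emph{arithmetic} if $\ff$ is perfect and $\Gamma$ is arithmetic. It is \emph{of rank one} if $F$ is the almost direct product of a compact group and a simple group of real rank one with finite center.
\end{definition}

\begin{proposition}\label{prop:reduce}
Apart from a countable set, the $k$-semistable points of $\phi$ form a countable union of sets $S$ with the following property. There is a system $(F,\Gamma,A,u,S)$, where $F/\Gamma=Fy$ is a closed orbit in $L/\Lambda$ with invariant probability measure $\mu$. For each $s\in S$ there is $z\in Z$ such that $\mu_{\phi(s)}=z\mu$ and
\begin{equation}\label{eq:reduce}
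a_t\phi(s+\eta)x_0=\epsilon\, z\,a_tu(s+\eta)y,
\end{equation}
where $\epsilon\in G$ tends to $e$ as $T\to\infty$, uniformly for $\eta\in B_T$ and $t\in[T,2T]$. Under the hypotheses of Theorem~\ref{thm:B}, the system is arithmetic or of rank one.
\end{proposition}

\begin{proof}
Let $S$ be the set of $k$-semistable points $s$ for which a given model $(M,g)$ is used to define $\mu_{\phi(s)}$. Discard its isolated points and the points where $(*)$ fails. Let $y=gx_0$ and $Fy=\overline{My}$, and let $\Gamma$ be the stabilizer of $y$ in $F$.

On an open set containing $S$ we have $\phi=pu_0g$, with $C^r$ curves $p$ in $P$ and $u_0$ in $U^+$. Define $u$ by projecting $\log u_0$ linearly onto $\fm^+$. The curves $u$ and $u_0$ agree on the original set $S$, so they have the same $r$-jet at each remaining point. Since $\kappa r\ge3\beta_1$, this gives \eqref{eq:reduce}, with $z$ the $Z$-component of $p(s)$. Properties (S1) and (S2) follow from the construction and Proposition~\ref{prop:star}.

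Let $v$ be as in (S3). By Chevalley's theorem and since $\fm$ is perfect, some representation of $G$ contains a vector $v_M$ whose stabilizer has Lie algebra $\fm$. We apply Lemma~\ref{lem:struct} to $\tilde v=g^{-1}(v,v_M)$. Only countably many $k$-semistable points satisfy $\phi(s)\in\cS(p_i)$, since they are isolated.

Suppose that some other $s\in S$ has $u(s)v\in V^{0-}$. Then $\pi^+\phi(s)\tilde v=0$, so $\phi(s)$ is covered by a model $(M',g')$ with $M'$ fixing $g'\tilde v$. Put $c=g'g^{-1}$. The group $c^{-1}M'c$ lies in $M$ and fixes $v$, so it lies in the stabilizer $F_v$ of $v$ in $F$. The orbit $F_vy$ is closed, because $\Gamma v$ is locally finite. Hence $\overline{M'g'x_0}\subset cF_vy$, and $(M',g')$ has dimension at most $\dim F_v<\dim F$. This contradicts minimality, and (S3) follows.

If $\Lambda$ is arithmetic, then $g^{-1}Fg$ corresponds to the smallest $\Q$-subgroup containing $g^{-1}Mg$ \cite[Proposition 3.2]{Sha91}. That group is perfect, since $M$ is. So the system is arithmetic.

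If $L$ has real rank one, then $F$ lies in no proper parabolic subgroup. Indeed, the derived algebra of such a subgroup contains no nonzero $\R$-diagonalizable element, whereas $A\in[\fm,\fm]$. So $F$ is reductive, and the system is of rank one.
\end{proof}

\section{Translated trajectories near singular sets}\label{sec:sing}
Fix a system. Let $\mu$ be the invariant probability measure on $F/\Gamma$, and put $\cH=\cH(F,\Gamma)$. For $H\in\cH$ choose a generator $p_H$ of $\ext^{\dim H}\fh$. The orbit $\Gamma p_H$ is locally finite \cite[Theorem 3.4]{DM93}.

If the system is arithmetic, then $\Gamma$ preserves a lattice $\ff_\Z\subset\ff$, and hence the lattice $\Delta=\ext^*\ff_\Z$ in $V$. Each $H\in\cH$ then comes from a $\Q$-subgroup \cite[Proposition 3.2]{Sha91}, and we choose $p_H\in\Delta$. If $H$ is normal, the image of $\Gamma$ in $F/H$ is again arithmetic \cite{Bor69}.

\subsection{Non-divergence and linearization}
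We use three standard facts about polynomials of bounded degree on an interval $J$.
\begin{itemize}
\item $\sup_J|Q|\asymp\sum_i|J|^i|Q^{(i)}(\eta)|$ for every $\eta\in J$.
\item $\sup_J|Q_1Q_2|\asymp\sup_J|Q_1|\,\sup_J|Q_2|$.
\item The set where $|Q|<\varepsilon\sup_J|Q|$ has measure $O(\varepsilon^\alpha|J|)$ for some $\alpha>0$.
\end{itemize}
A map $\Theta\colon\R\to F$ is \emph{polynomial of degree at most $d$} if its matrix entries on $V$ are.

\begin{theorem}[{\cite[Theorem 5.2]{KM98}}]\label{thm:KM}
Let $|\cdot|_\eta$, $\eta\in\R$, be a continuous family of Euclidean norms on $\R^D$. Suppose that the squared covolume of each primitive subgroup of $\Z^D$ is a polynomial in $\eta$ of degree at most $d$, with supremum at least $c>0$ on $J$. Then the set of $\eta\in J$ for which some nonzero $v\in\Z^D$ has $|v|_\eta\le\varepsilon$ has measure $O(\varepsilon^\alpha|J|)$. The constants depend only on $D,d,c$.
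\end{theorem}

\begin{theorem}[{\cite[Theorem 2.2]{Sha96}}]\label{thm:ND}
There is a locally finite $\Gamma$-invariant set $\Omega_0\subset V\setminus\{0\}$ with the following property. Given $d$ and $R,\varepsilon>0$, there is a compact set $K\subset F/\Gamma$ such that for each polynomial map $\Theta$ of degree at most $d$ and each bounded interval $J$, either $\sup_J\|\Theta v\|<R$ for some $v\in\Omega_0$, or $\Theta(\eta)\Gamma\in K$ on a proportion at least $1-\varepsilon$ of $J$.
\end{theorem}

In two cases we make a specific choice of $\Omega_0$.

For an arithmetic system we take $\Omega_0=\Delta\setminus\{0\}$. This is allowed by Theorem~\ref{thm:KM}, because $\Ad(g_i)\ff_\Z$ has short vectors whenever $g_i\Gamma\to\infty$. Indeed, there are then $\gamma_i\ne e$ in $\Gamma$ with $g_i\gamma_ig_i^{-1}\to e$ \cite[Theorem 1.12]{Rag72}. They are eventually unipotent, and a fixed multiple of $\log\gamma_i$ lies in $\ff_\Z$.

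For a system of rank one we take $\Omega_0=\bigcup_j\Gamma p_{N_j}$, where the $N_j$ are the unipotent radicals at the cusps. By \cite{GR70}, the shortest vector of $g\Omega_0$ tends to zero exactly when $g\Gamma\to\infty$, and at most one pair $\pm v\in\Omega_0$ has $\|gv\|$ below a fixed constant. These two facts and the polynomial estimates give the required property.

Let $W=\exp(\R Y)$ be a nontrivial $\Ad$-unipotent subgroup. For $H\in\cH$ put
\[
\mathcal A_H=\{v\in\ext^{\dim H}\ff:Y\wedge v=0\},\qquad N(H,W)=\{g\in F:gp_H\in\mathcal A_H\}.
\]
Let $N^*(H,W)$ be obtained from $N(H,W)$ by removing all $N(H',W)$ with $H'\in\cH$ and $H'\subsetneq H$.

\begin{theorem}[{Ratner \cite{Rat91a}; see \cite[Theorem 2.2]{MS95}}]\label{thm:Ratner}
A $W$-invariant probability measure on $F/\Gamma$ is concentrated on the union of the sets $N^*(H,W)\Gamma/\Gamma$. Almost every ergodic component on such a set is the invariant measure on $gH\Gamma/\Gamma$ for some $g\in N^*(H,W)$.
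\end{theorem}

\begin{theorem}[{\cite{DM93}, \cite[Theorem 4.1]{Sha96}}]\label{thm:lin}
Given $d$, $\varepsilon>0$ and a compact set $C\subset N^*(H,W)\Gamma/\Gamma$, there is a compact set $\mathcal D\subset\mathcal A_H$ with the following property. For each neighborhood $\Phi$ of $\mathcal D$ there is a neighborhood $\mathcal O$ of $C$ such that for each polynomial map $\Theta$ of degree at most $d$ and each bounded interval $J$, either $\Theta(J)v\subset\Phi$ for some $v\in\Gamma p_H$, or $\Theta(\eta)\Gamma\in\mathcal O$ on a proportion less than $\varepsilon$ of $J$.
\end{theorem}

\subsection{The unipotent direction}
Assume that $F/\Gamma$ is not a point. Write $u'u^{-1}=\sum_{\beta>0}\omega_\beta$ according to weights. After removing a countable set from $S$, we may assume the following for each $s\in S$.
\begin{itemize}
\item Each $\omega_\beta$ either is nonzero at $s$ or has zero $(r-1)$-jet at $s$.
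\item $\pi^+u(s)v\ne0$ for all $v\in\Gamma p_H$ and all non-normal $H\in\cH$. This uses (S3).
\end{itemize}
Fix $s\in S$. Some $\omega_\beta(s)$ is nonzero. Otherwise $u$ has constant $r$-jet, and $(*)$ forces $\ff^-=0$. Then $\ff^+=0$ by unimodularity, contrary to (S1). Let $\sigma$ be the largest $\beta$ with $\omega_\beta(s)\ne0$, and put $Y=\omega_\sigma(s)$ and $W=\exp(\R Y)$. Note that $\sigma>\kappa$.

Let $\theta(\eta)$ be the exponential of the Taylor polynomial of $\log u(s+\eta)$ of degree $r$, and put $\Theta_t=a_t\theta$. These maps are polynomial of some fixed degree $d$. Since $\kappa r\ge3\beta_1$, there is $c>0$ such that, uniformly for $\eta\in B_T$ and $t\in[T/2,2T]$,
\begin{gather}
a_tu(s+\eta)\Theta_t(\eta)^{-1}\to e\qquad(T\to\infty),\label{eq:taylor}\\
e^{-\sigma t}\,\Theta_t'(\eta)\Theta_t(\eta)^{-1}=Y+O(e^{-cT}).\label{eq:dirY}
\end{gather}
Lemma~\ref{lem:stab} applies to $\theta$ at $0$.

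Let $N$ be the normal closure of $W$ in $F$, and write $\overline{N\Gamma}=H_s\Gamma$ with $H_s\in\cH$. The lattice $\Gamma$ normalizes $H_s$ and fixes $p_{H_s}$ up to sign. So $g\Gamma\mapsto\pm gp_{H_s}$ sends $\mu$ to an invariant probability measure on $V/\pm$. By Poincar\'e recurrence, $\exp\ff^\pm$ fixes $p_{H_s}$, and by (S1) so does $F$. Thus $H_s$ is normal, and $\ext^*(\ff/\fh_s)$ embeds equivariantly in $V$ by wedging with $p_{H_s}$.

It follows that the images of $\Gamma,A,u$ in $F/H_s$, together with $S$, form a system of smaller dimension. The quotient is arithmetic if the original system is, and it is trivial if the original system is of rank one. There are only countably many possibilities for $H_s$. So a statement about all but countably many $s$ can be proved by induction on $\dim F$.

Let $\cC$ be the space of bounded functions on $F/\Gamma$ that are uniformly continuous under left translation. For $f\in\cC$ let $\bar f\in\cC$ be its average over the $H_s$-orbits, which is a function on the quotient. Write $f_t(\eta)=f(\Theta_t(\eta)\Gamma)$.

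\begin{proposition}\label{prop:dich}
Let $f\in\cC$ and $\varepsilon>0$. There exist finitely many sets $\Omega_i$, each equal to $\Omega_0$ or to $\Gamma p_H$ with $H$ non-normal, bounded open sets $\Phi_i\subset V$, compact neighborhoods $\Psi_i$ of $\overline{\Phi_i}$, a non-negative $f'\in\cC$, and $T_0>0$ with the properties below. Let $T\ge T_0$ and $t\in[T,2T]$. Call an interval $J\subset B_T$ \emph{exceptional} if $\Theta_t(J)v\subset\Phi_i$ for some $i$ and some $v\in\Omega_i$.
\begin{enumerate}[(1)]
\item $\mu(f')<\varepsilon$, and $f'(g\Gamma)=1$ whenever $g\Omega_i$ meets $\Psi_i$ for some $i$.
\item If $e^{\sigma t}|J|\ge T_0$ and $J$ is not exceptional, then $\big|\int_J(f_t-\bar f_t)\big|\le\varepsilon|J|$.
\item $B_T$ is not exceptional.
\end{enumerate}
\end{proposition}

\begin{proof}
List the pairs $(\Omega_i,\mathcal D_i)$, $i\ge1$, in which $\Omega_i=\Gamma p_H$ with $\emptyset\ne N(H,W)\ne F$, and $\mathcal D_i$ is a closed ball of integer radius about $0$ in $\mathcal A_H$. Such an $H$ is not normal, and $N(H,W)$ is null, being a proper analytic subset of $F$. Put $\mathcal D_0=\{0\}$.

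For every $i\geq0$, the set of $g\Gamma$ such that $g\Omega_i$ meets $\mathcal D_i$ is null. So we can choose neighborhoods $\Phi_i$ of $\mathcal D_i$ and $\Psi_i$ of $\overline{\Phi_i}$ such that the closed set $\{g\Gamma:g\Omega_i\cap\Psi_i\ne\emptyset\}$ has measure less than $2^{-i-1}\varepsilon$. For any finite subfamily, a function $f'$ as in (1) then exists, with $1-f'$ compactly supported.

By Lemma~\ref{lem:stab}, we can take $\Phi_0$ so small that $\Omega_0$ does not make $B_T$ exceptional. For $i\ge1$, the same lemma leaves only finitely many $v\in\Omega_i$ to consider, and each of them has $\|\Theta_t(0)v\|\to\infty$. So (3) holds for any finite subfamily once $T_0$ is large.

Suppose that (2) fails for every finite subfamily and every $T_0$. We get $T_j\to\infty$, times $t_j$ and intervals $J_j$ with $e^{\sigma t_j}|J_j|\to\infty$, such that $J_j$ is not exceptional for the indices $i\le j$ but violates the inequality. Let $\lambda_j$ be the image of the normalized Lebesgue measure on $J_j$ under $\eta\mapsto\Theta_{t_j}(\eta)\Gamma$. By Theorem~\ref{thm:ND} we may assume that $\lambda_j$ converges to a probability measure $\lambda$.

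By \eqref{eq:dirY}, we have $\Theta_t(\eta+\tau e^{-\sigma t})\Theta_t(\eta)^{-1}\to\exp(\tau Y)$ for each fixed $\tau$. Hence $\lambda$ is $W$-invariant. Theorem~\ref{thm:lin} shows that $\lambda$ gives no mass to $N^*(H,W)\Gamma/\Gamma$ when $N(H,W)\ne F$. If $N(H,W)=F$, then $H$ contains $N$, and therefore contains $H_s$. By Theorem~\ref{thm:Ratner}, $\lambda$ is $H_s$-invariant. Thus $\lambda(f-\bar f)=0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:local}
For all but countably many $s\in S$ and every $f\in\cC$, the average of $f_t$ over $B_T$ tends to $\mu(f)$ as $T\to\infty$, uniformly for $t\in[T,2T]$.
\end{corollary}

\begin{proof}
By (2) and (3) we may replace $f$ by $\bar f$. The claim follows by induction on $\dim F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} for curves]
Proposition~\ref{prop:reduce}, \eqref{eq:taylor} and Corollary~\ref{cor:local} give \eqref{eq:shrink}. For \eqref{eq:A} we may assume that $\xi\in C_c(O)$. Replacing $f(a_t\phi(s)x_0)$ by its average over $s+B_t$ changes the integral by $o(1)$. Now apply dominated convergence.
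\end{proof}

\section{Critical scales and Birkhoff averages}\label{sec:birk}
We keep the notation of Section~\ref{sec:sing}, and assume that the system is arithmetic or of rank one. Here $T$ is a large integer and, unless stated otherwise, $t$ is an integer in $[T,2T]$. Measures and norms on $B_T$ are normalized to total mass one.

For $l\in\Z$ put $\delta_l=2^{-l}|B_T|$. For $l\ge0$, let $J_l(\eta)$ be the dyadic subinterval of $B_T$ of length $\delta_l$ containing $\eta$, and let $\E_l$ be the operator of averaging over these intervals. We call $l$ the \emph{level}.

\begin{proposition}\label{prop:gap}
There is an integer $n$, and for all $T,t$ there are levels
\[
0=l_0^+\le l_1^-\le l_1^+\le\dots\le l_n^-\le l_n^+
\]
with the following properties.
\begin{enumerate}[(i)]
\item For each $l$, there are $O(T^{1/2})$ pairs $(t,j)$ with $l_j^-\le l<l_j^+$.
\item $e^{\sigma t}\delta_{l_n^-}\to\infty$ and $e^{\sigma t}\delta_{l_n^+}\to0$ as $T\to\infty$, uniformly in $t$.
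\item Let $R>0$, and let $\Omega$ be $\Omega_0$ or $\Gamma p_H$ with $H$ non-normal. For all $\eta$ outside a set of measure $O(1/T)$ the following holds. If $l_j^->0$ and $v\in\Omega$ satisfies $\|\Theta_tv\|\le R$ on $J_{l_j^-}(\eta)$, then the oscillation of $\Theta_tv$ on $J_{l_{j-1}^+}(\eta)$ is $o(1)$, uniformly in $t,j,\eta,v$.
\end{enumerate}
\end{proposition}

To prove this, put $\rho=(\log T)^2$ and $q=\lceil K\rho\rceil$, where $K$ is a large constant. Let $l^*=l^*(t)$ be the level with $1\le e^{\sigma t}\delta_{l^*}<2$. Then $l^*\asymp T$.

\subsection{Arithmetic systems}
Let $D=\dim V$. Define Euclidean norms on $V$ by
\[
|v|_{l,t,\eta}^2=\sum_{i=0}^d\delta_l^{2i}\,\|\Theta_t^{(i)}(\eta)v\|^2.
\]
They decrease as $l$ increases, and $|v|_{l,t,\eta}\asymp\sup_{J_l(\eta)}\|\Theta_tv\|$ for $l\ge0$. For a primitive subgroup $E\subset\Delta$, let $p_E\in\ext^*V$ be the wedge of a basis. Let $c_{l,t}(E,\eta)$ be the covolume of $E$ in the norm above, and put
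\[
h_{l,t}(E)=\log\sup_{\eta\in B_T}c_{l,t}(E,\eta),\qquad h_{l,t}(0)=0.
\]
The function $c_{l,t}(E,\cdot)^2$ is a polynomial of bounded degree. Since $c_{l,t}(E,\eta)\ge\|\Theta_t(\eta)p_E\|$, Lemma~\ref{lem:stab} gives
\begin{equation}\label{eq:hlow}
h_{l,t}(E)\ge\log\|p_E\|-O(1)\ge-O(1).
\end{equation}
Write $E+E'$ for the primitive hull of the sum. Covolumes satisfy $c(E+E')c(E\cap E')\le c(E)c(E')$. Taking suprema and using \eqref{eq:hlow}, we get
\begin{equation}\label{eq:hsub}
h_{l,t}(E+E')\le h_{l,t}(E)+h_{l,t}(E')+O(1).
\end{equation}

The first lemma is a form of quantitative non-divergence relative to a Harder--Narasimhan filtration; compare \cite{dS23}.

\begin{lemma}\label{lem:HN}
For each $(l,t)$ there is a primitive subgroup $E$ with $h_{l,t}(E)\le D\rho$ and the following property. For $\eta$ outside a set of measure $O(e^{-\alpha\rho})$, where $\alpha>0$ is a constant, we have $c_{l,t}(E,\eta)\ge e^{-\rho}$, and $E$ contains every $v\in\Delta$ with $|v|_{l,t,\eta}\le e^{\rho/2}$.
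\end{lemma}

\begin{proof}
We omit the indices $l,t$. By \eqref{eq:hlow} we can choose $E$ maximizing $\rho\rk E-h(E)$. Then $h(E)\le D\rho$. The lower bound on $c(E,\eta)$ follows from \eqref{eq:hlow} and the polynomial estimates.

Give $\Delta/E$ the quotient norm multiplied by $e^{-h(E)-\rho}c(E,\eta)$. If $E'/E$ is primitive of rank $b\ge1$, its covolume is
\[
e^{-b(h(E)+\rho)}\,c(E,\eta)^{b-1}\,c(E',\eta).
\]
The square of this is a polynomial of bounded degree. Its supremum on $B_T$ is comparable to $e^{h(E')-h(E)-b\rho}$, which is at least $1$ by the choice of $E$. A vector $v\notin E$ with $|v|_\eta\le e^{\rho/2}$ gives a nonzero class of norm at most $e^{-\rho/2}$. Now apply Theorem~\ref{thm:KM}.
\end{proof}

\begin{definition}[Critical level]
A level $l$ with $-q<l\le l^*$ is \emph{critical at time $t$} if there is a primitive subgroup $E$, called a \emph{witness}, such that
\[
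h_{l,t}(E)\le D\rho\qquad\text{and}\qquad h_{l-q,t}(E)\ge q/2.
\]
\end{definition}

\begin{lemma}\label{lem:few}
For each $t$, the critical levels are covered by $D$ intervals of length $q$. Each level is critical at $O(q)$ times.
\end{lemma}

\begin{proof}
We first show the following. Let $E$ be a witness for $(l,t)$, and let $E'$ be a sum of at most $D$ subgroups, each with $h_{l-q,t}\le D\rho+O(1)$. Then $E\not\subset E'$.

Suppose that $E\subset E'$. The norm at level $l-q$ dominates the norm at level $l$, and the same is true of the quotient norms on $E'/E$. Hence
\[
c_{l-q,t}(E,\eta)\,c_{l,t}(E',\eta)\le c_{l-q,t}(E',\eta)\,c_{l,t}(E,\eta).
\]
Taking suprema and using \eqref{eq:hlow} and \eqref{eq:hsub}, we get $q/2\le(D^2+D)\rho+O(1)$. This is false if $K$ is large.

Now let $l_1<\dots<l_{D+1}$ be critical at time $t$, with gaps at least $q$ and witnesses $E_i$. For $i<j$ we have $h_{l_j-q,t}(E_i)\le h_{l_i,t}(E_i)\le D\rho$. So $E_j\not\subset\sum_{i<j}E_i$ for every $j$. This is impossible, since $\Delta$ has rank $D$. The first assertion follows.

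For the second, decompose by weights:
\[
c_{l-q,t}(E,\eta)^2=\sum_\beta e^{2\beta t}\gamma_\beta(\eta).
\]
Here $\beta$ runs over a fixed finite set, and $\gamma_\beta\ge0$ does not depend on $t$. Since $\delta_{l-q}\le1$, we have $\sum_\beta\gamma_\beta=O(\|p_E\|^2)$. Treating $\beta\le0$ and $\beta>0$ separately, we find $c>0$ such that for $0\le t'\le t$,
\[
c_{l-q,t'}(E,\eta)\le O(\|p_E\|)+e^{-c(t-t')}c_{l-q,t}(E,\eta).
\]
Let $E$ be a witness for $(l,t)$. Then $\|p_E\|=O(e^{D\rho})$ by \eqref{eq:hlow}, and $c_{l-q,t}(E,\eta)\le2^{qdD}e^{D\rho}$. So there is a constant $K'$ such that $h_{l-q,t'}(E)\le D\rho+O(1)$ whenever $t'\le t-K'q$.

If $l$ were critical at times $t_1<\dots<t_{D+1}$ with gaps at least $K'q$, the witnesses would satisfy $E_i\not\subset\sum_{j>i}E_j$ for every $i$. This is again impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap} for arithmetic systems]
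Consider the levels $l\ge0$ within distance $q$ of $l^*$ or of a critical level. By Lemma~\ref{lem:few} they form at most $n=D+1$ runs of consecutive integers. Let $[l_j^-,l_j^+]$ be these runs, preceded by copies of $[0,0]$ if there are fewer than $n$. Each level lies in a run for $O(q^2)$ values of $t$, which gives (i). The last run contains $[l^*-q,l^*+q]$, which gives (ii). If $l_j^->0$, there is no critical level in $(l_{j-1}^+-q,\,l_j^-]$.

Remove the sets excluded in Lemma~\ref{lem:HN} for all $t$ and all $-q<l\le l^*$. Their total measure is $O(T^2e^{-\alpha\rho})=O(1/T)$. Let $\eta$ be a remaining point, and let $v\in\Omega\subset\Delta$ be as in (iii). Write $|v|_l=|v|_{l,t,\eta}$. We have $|v|_{l_j^-}\le R'$ for a constant $R'$.

We claim that $|v|_{l_{j-1}^+-q}\le2R'$. If not, there is a level $l\in(l_{j-1}^+-q,\,l_j^-]$ with $|v|_l\le2R'<|v|_{l-1}$. The term $i=0$ in $|v|_{l-1}^2$ is at most $R'^2$, so the other terms sum to more than $R'^2$. Therefore
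\[
|v|_{l-q}\ge2^{q-1}R'\ge2^{q-2}|v|_l.
\]
The vector $v$ lies in the subgroup $E$ given by Lemma~\ref{lem:HN} for $(l,t)$. Since one norm dominates the other on all of $E$,
\[
c_{l-q,t}(E,\eta)\ge2^{q-2}c_{l,t}(E,\eta)\ge2^{q-2}e^{-\rho}\ge e^{q/2}.
\]
Thus $l$ is critical, a contradiction. The claim shows that the oscillation of $\Theta_tv$ on $J_{l_{j-1}^+}(\eta)$ is $O(2^{-q}R')$.
\end{proof}

\subsection{Systems of rank one}
\begin{proof}[Proof of Proposition~\ref{prop:gap} for systems of rank one]
Take $n=1$ and $l_1^\pm=l^*\pm q$, so that (i) and (ii) hold. We show that outside a set of measure $O(1/T)$ there is no vector $v$ as in (iii).

Let $P_i$ be homogeneous generators of positive degree for the $F$-invariant polynomials on $V$, and put $I(v)=\max_i|P_i(v)|^{1/\deg P_i}$. This function is constant on $\Gamma p_H$, and it vanishes on $\Omega_0$. For $w\in V^0$, the Iwasawa decomposition shows that $\|gw\|\ge c\|w\|$ for all $g\in F$. A real vector on which $I$ vanishes has $0$ in the closure of its orbit \cite{Bir71}. Hence $I(w)\asymp\|w\|$ on $V^0$.

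For real $t\in[3T/4,2T]$ put $t'=t-2\rho/\beta_0$. Call an interval $J\subset B_T$ \emph{long at time $t$} if $e^{\sigma t}|J|\ge2^{q/2}$. We claim that if $J$ is long at time $t$ and $\|\Theta_tv\|\le e^\rho$ on $J$, then
\begin{equation}\label{eq:back}
\|\Theta_{t'}v\|\le O(I(v))+o(1)\quad\text{on }J.
\end{equation}
Indeed, $\|\Theta_t'v\|=O(e^\rho/|J|)$, so \eqref{eq:dirY} gives $\|Y\Theta_tv\|=O(e^\rho2^{-q/2})$. In rank one, $Y$ and a multiple of $A$ extend to an $\mathfrak{sl}_2$-triple, so $Y$ is injective on $V^-$. Hence $\|\pi^-\Theta_tv\|=O(e^\rho2^{-q/2})$. If $K$ is large, both $\pi^-\Theta_{t'}v$ and $\pi^+\Theta_{t'}v$ are $o(1)$. Since $I(\Theta_{t'}v)=I(v)$, the claim follows.

Suppose that $v\in\Omega$ satisfies $\|\Theta_tv\|\le R$ on a long dyadic interval $J$. Let $J^*\supset J$ be the largest dyadic interval on which $\|\Theta_tv\|\le e^\rho$. Then $J^*\ne B_T$. For $\Omega=\Omega_0$ this follows from \eqref{eq:back} and Lemma~\ref{lem:stab}. For $\Omega=\Gamma p_H$ these two statements leave finitely many $v$, and for each of them $\|\Theta_t(0)v\|$ grows exponentially in $t$.

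Therefore $\sup_{J^*}\|\Theta_tv\|\asymp e^\rho$, and $\|\Theta_tv\|\le R$ only on a proportion $O(e^{-\alpha\rho})$ of $J^*$. It remains to bound the overlap of the intervals $J^*$.

Let $\Omega=\Omega_0$. By \eqref{eq:back}, $\Theta_{t'}v=o(1)$ on $J^*$. So each $\eta$ belongs to $J^*$ for at most two pairs $(v,J^*)$. Hence the union of the intervals $J$ has measure $O(e^{-\alpha\rho})$.

Let $\Omega=\Gamma p_H$, with $t\geq T$ and $J$ of level $l^*-q$. If $K$ is large, $J^*$ is long at time $t'$. By the previous case, the intervals $J^*$ on which some vector of $\Theta_{t'}\Omega_0$ has norm at most $1$ cover a set of measure $O(e^{-\alpha\rho})$. For each of the others, Theorem~\ref{thm:ND} shows that $\Theta_{t'}(\eta)\Gamma$ lies in a fixed compact set on at least half of $J^*$. At such a point $\eta$, only $O(1)$ vectors $v\in\Omega$ satisfy \eqref{eq:back}. So the measures of these $J^*$, summed over the pairs $(v,J^*)$, total $O(1)$. Again the intervals $J$ cover a set of measure $O(e^{-\alpha\rho})$. Summing over $t$ completes the proof.
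\end{proof}

\subsection{Proof of Birkhoff genericity}
Call a family $(g_t)$ of functions on $B_T$, indexed by $T$ and $t$, \emph{negligible} if $g_t=\zeta_t+b_t$ with
\[
\|b_t\|_1=O(1/T),\qquad\|\zeta_t\|_2=O(1),\qquad\zeta_t=\sum_{l\in\Sigma_t}(\E_{l+1}-\E_l)\zeta_t,
\]
where each $l$ lies in $O(T^{1/2})$ of the sets $\Sigma_t$. Negligible families form a vector space. It is preserved by $g_t\mapsto\E_{l(t)}g_t$ for any choice of levels $l(t)$. Martingale differences of distinct levels are orthogonal, so the Cauchy--Schwarz inequality gives $\|\sum_t\zeta_t\|_2^2=O(T^{1/2})\sum_t\|\zeta_t\|_2^2$. Hence for every set $\mathcal T$ of times,
\begin{equation}\label{eq:negl}
\Big\|\sum_{t\in\mathcal T}g_t\Big\|_1=O(T^{3/4}).
\end{equation}
We write $g_t\preceq c$ if, for large $T$, the function $g_t-c$ is bounded above by a negligible family.

\begin{proposition}\label{prop:chain}
For all but countably many $s\in S$, we have $f_t\preceq\mu(f)+\varepsilon$ for all $f\in\cC$ and $\varepsilon>0$.
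\end{proposition}

\begin{proof}
By induction on $\dim F$, we may assume that the statement holds for $\bar f$. We show by a second induction, on $j$, that
\begin{equation}\label{eq:chain}
\E_{l_j^+}f_t\preceq\mu(f)+\varepsilon\qquad\text{for all }f\in\cC\text{ and }\varepsilon>0.
\end{equation}
For $j=0$ this is Corollary~\ref{cor:local}. Let $j\ge1$, and apply Proposition~\ref{prop:dich} to $f$ and $\varepsilon$. Let $\chi_t$ be the indicator function of the union of the exceptional intervals of level $l_j^-$. By (2) and (ii),
\[
\E_{l_j^-}f_t\le\E_{l_j^-}\bar f_t+\varepsilon+2\|f\|_\infty\chi_t.
\]

Suppose that $\chi_t(\eta)=1$. Then $l_j^->0$ by (3), and $\Theta_t(J_{l_j^-}(\eta))v\subset\Phi_i$ for some $v\in\Omega_i$. Unless $\eta$ lies in the set excluded in (iii), it follows that $\Theta_t(J_{l_{j-1}^+}(\eta))v\subset\Psi_i$. By (1), $f'_t=1$ on that interval. Therefore
\[
\chi_t\le\E_{l_{j-1}^+}f'_t+b_t,\qquad\|b_t\|_1=O(1/T).
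\]
Applying \eqref{eq:chain} for $j-1$ to $f'$, we get $\chi_t\preceq2\varepsilon$.

The first induction gives $\E_{l_j^-}\bar f_t\preceq\mu(f)+\varepsilon$. By (i), the family $\E_{l_j^+}f_t-\E_{l_j^-}f_t$ is negligible. Altogether,
\[
\E_{l_j^+}f_t\preceq\mu(f)+2\varepsilon+4\|f\|_\infty\varepsilon.
\]
This proves \eqref{eq:chain}. Finally, $f_t-\E_{l_n^+}f_t\to0$ uniformly, by (ii) and \eqref{eq:dirY}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B} for curves]
Fix $f\in C_c(L/\Lambda)$ and $\varepsilon>0$. Put $T_j=j^{20}$, and let $\mathsf A_j(s)$ be the average of $f(a_t\phi(s)x_0)$ over the integers $T_j\le t<T_{j+1}$. The number of these integers is comparable to $T_j^{19/20}$.

We apply Proposition~\ref{prop:chain} to $\pm f(z\,\cdot)$, and use \eqref{eq:reduce}, \eqref{eq:taylor} and \eqref{eq:negl}. For almost every $s_0$ we obtain a constant $C(s_0)$ such that
\[
\big|\{s\in s_0+B_{T_j}:|\mathsf A_j(s)-\mu_{\phi(s_0)}(f)|>\varepsilon\}\big|\le C(s_0)\,j^{-4}\,|B_{T_j}|\qquad(j\ge C(s_0)).
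\]
Split these points $s_0$ into countably many sets $X$, on each of which $C(s_0)$ is bounded and $\mu_{\phi(s_0)}(f)$ varies by less than $\varepsilon$. A maximal $e^{-\kappa T_j}$-separated subset of $X$ gives a cover of $X$ by intervals $s_0+B_{T_j}$ of bounded total length. So the set of $s\in X$ with $|\mathsf A_j(s)-\mu_{\phi(s)}(f)|>2\varepsilon$ has outer measure $O(j^{-4})$.

By the Borel--Cantelli lemma, and since $\varepsilon$ is arbitrary, $\mathsf A_j(s)\to\mu_{\phi(s)}(f)$ almost everywhere. As $T_{j+1}/T_j\to1$, the discrete averages in \eqref{eq:B} converge. A countable dense family of functions $f$ gives one null set for all $f$. For the continuous averages, apply this to $\int_0^1f(a_\tau\,\cdot)\,d\tau$.
\end{proof}

\section{Submanifolds and Dirichlet's theorem}\label{sec:app}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B} for $\nu>1$]
Let $\phi$ be $k$-semistable at $s$. Put $N=(k+1)^\nu$ and
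\[
\gamma(\eta)=\big(\eta^{N+1},\ \eta^{N+(k+1)},\ \dots,\ \eta^{N+(k+1)^{\nu-1}}\big).
\]
Substituting $\gamma$ turns the monomials of degree at most $k$ into distinct powers of $\eta$, with exponents less than $k'=N(k+1)$. The Taylor remainder becomes $o(\eta^{k'})$. So the curve $\eta\mapsto\phi(s+\gamma(\eta))$ is $k'$-semistable at $0$. By openness, the curves $\eta\mapsto\phi(s'+\gamma(\eta))$ are $k'$-semistable for all small $\eta$ and all $s'$ near $s$. Both theorems apply to them.

By Fubini's theorem there are arbitrarily small $\eta$ such that \eqref{eq:B} holds at $s'+\gamma(\eta)$ for almost every $s'$ near $s$. Hence it holds almost everywhere near $s$.

Let $\xi$ be continuous and supported near $s$. By Fubini's theorem and dominated convergence, \eqref{eq:A} holds for $\xi_\varepsilon=\varepsilon^{-1}\int_0^\varepsilon\xi(\cdot-\gamma(\eta))\,d\eta$. Since $\xi_\varepsilon\to\xi$ in $L^1$, it holds for $\xi$. Such functions span a dense subspace of $L^1(O)$.
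\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
If $\mu_h\ne\mu_{L/\Lambda}$, then $h\in P(F\cap G)g$ for one of the countably many models of Lemma~\ref{lem:count}, with $F\ne L$. So (b) implies (d). By Theorems~\ref{thm:A} and~\ref{thm:B}, (d) implies (c) and genericity.

Suppose that (b) fails for $(F,g)$. Then there is a compact set $C\subset Z$ such that, for a set of $s$ of positive measure, $a_t\phi(s)x_0$ approaches the closed set $CFgx_0$ uniformly. This set is null. Otherwise $\mathfrak z+\ff=\fl$, so $\ff$ contains $\fg^\pm$ and hence $\fg$, and the density of $Gx_0$ forces $F=L$. Thus both (c) and genericity fail.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
We use Dani's correspondence, as in \cite{KW08}. The system \eqref{eq:dir} is insoluble exactly when $a_{\log N}\phi(s)x_0\in K_\lambda$. The set $K_\lambda$ is compact, has null boundary, and contains a neighborhood of $x_0$. So Corollary~\ref{cor:C} gives the logarithmic density.

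Let $X$ be the set of $s$ for which \eqref{eq:dir} is soluble for all $N_i$ with $i\ge i_0$. Apply \eqref{eq:A} with $\xi=1_X$ and with a nonzero $f\ge0$ supported in $K_\lambda$. This shows that $X$ is null. Taking the union over $i_0$ and rational $\lambda$ proves the second assertion.

Now let $m=1$, and index the standard basis by $0,\dots,n$. Every basis multivector involving $e_0$ has non-negative weight. The contraction of $\phi(s)p$ with $e_0^*$ is the image under $\phi(s)$ of the contraction of $p$ with $(1,\Psi(s))$. If the derivatives of $(1,\Psi)$ of order at most $k$ span $\R^{n+1}$, this has nonzero $k$-jet. So (a) holds.

For (b) it suffices to show that a perfect subalgebra $\fm\ni A$ equals $\mathfrak{sl}_{n+1}$, since then $\mu_h=\mu_{L/\Lambda}$ for all $h$. The trace of $A$ vanishes on every $\fm$-subquotient of $\R^{n+1}$. Since $A$ has one positive eigenvalue and $n$ negative ones, $\R^{n+1}$ is irreducible. Hence $\fm$ is semisimple.

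The matrices $E_{0j}$ have weights greater than $1$, and the $E_{ij}$ with $i,j\ge1$ have weights in $(-1,1)$. So $\fm^+=(e_0\otimes\Xi)\oplus\mathfrak n$, where $\Xi$ is a space of covectors vanishing at $e_0$, and the matrices in $\mathfrak n$ have zero first row and column. Taking commutators gives $\Xi\mathfrak n\subset\Xi$. Thus $\R e_0^*+\Xi$ is $\fm^+$-invariant, while $\R e_0^*$ is $\fm^{0-}$-invariant. By irreducibility and the Poincar\'e--Birkhoff--Witt theorem, $\dim\Xi=n$. So $\fm$ contains every $E_{0j}$. Its trace form is nondegenerate, so it also contains every $E_{j0}$. These matrices generate $\mathfrak{sl}_{n+1}$.
\end{proof}

\end{document}
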